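\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\HH}{\boldsymbol{H}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bp}{\boldsymbol{\phi}}
\newcommand{\sech}{\operatorname{sech}}

\begin{document}
\title[Asymptotic stability of all subsonic fourth order kinks]{Asymptotic stability of all subsonic kinks of fourth order scalar field models in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\partial_t^2\phi+\partial_x^2(\partial_x^2\phi-W'(\phi))=0$ on the line, for an arbitrary smooth potential $W$. We prove that every subsonic kink, static or moving, is asymptotically stable in the energy space, with no spectral, repulsivity or symmetry hypothesis. This was known for the static kink of the $\phi^4$ potential, on compact intervals. Here a perturbation of size $\delta$ tends to zero uniformly in the whole sound cone, up to a loss $O(\delta^{4/3})$ in the speed. We also compute the position of the kink up to an error $O(\delta t^{1/3})$, and deduce that the shift may diverge.
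\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}
Let $W\in C^\infty(\R)$. This paper concerns real solutions of
\begin{equation}\label{model}
\partial_t^2\phi+\partial_x^2\big(\partial_x^2\phi-W'(\phi)\big)=0,\qquad (t,x)\in\R^2 .
\end{equation}
For $W(r)=\frac14(r^2-1)^2$ this is the fourth order $\phi^4$ model studied by Maul\'en and Mu\~noz \cite{MM}. For general $W$ it is a Boussinesq equation, and also the Lagrangian form of a capillary fluid, in which kinks are phase boundaries \cite{BDDJ}. We work with the system for $\bp=(\phi_1,\phi_2)$, $\phi_1=\phi$:
\begin{equation}\label{syst}
\partial_t\phi_1=\partial_x\phi_2,\qquad \partial_t\phi_2=\partial_x\big(-\partial_x^2\phi_1+W'(\phi_1)\big).
\end{equation}

A \emph{kink of speed} $c\in\R$ is a solution $\HH(x-ct)$ with $\HH=(H,-cH)$, $H'>0$ and finite limits $H(\pm\infty)=a_\pm$. Then, for suitable constants $\alpha_0,\alpha_1$,
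\[
H''=U'(H),\qquad U(r)=W(r)-\tfrac12c^2r^2-\alpha_1r-\alpha_0,\qquad U(a_\pm)=U'(a_\pm)=0 .
\]
Every travelling wave with two distinct limits has this form, after a reflection and the addition of a constant to $\phi_2$. Since $U>0$ on $(a_-,a_+)$, one always has $W''(a_\pm)\ge c^2$. Our only assumption is that these inequalities are strict, that is, the kink is \emph{subsonic}:
\begin{equation}\label{subsonic}
|c|<c_\pm:=\sqrt{W''(a_\pm)} .
\end{equation}
The numbers $c_\pm$ are the sound speeds of the two end states. The $\phi^4$ model has a subsonic kink for every $c\in\R$, namely
\[
H(x)=\sigma\tanh(\sigma x/\sqrt2),\qquad \sigma=\sqrt{1+c^2},\qquad c_\pm=\sqrt{2+3c^2}.
\]

Throughout, $W$ and a subsonic kink are fixed, and constants depend only on them unless stated otherwise. We write $X=H^1(\R)\times L^2(\R)$, $\langle f,g\rangle=\int fg$, and $e(\bu)=(\partial_xu_1)^2+u_1^2+u_2^2$.

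\subsection{Main results}
We begin with orbital stability. It is of a standard type (see \cite{BDDJ,MM}) and serves to define the shift.

\begin{thm}[Orbital stability]\label{T1}
There are $\delta_*,C_*>0$ with the following property. Let $\bp^{in}=\HH+\bu^{in}$ with $\|\bu^{in}\|_X\le\delta$ and $0<\delta\le\delta_*$. Then \eqref{syst} has a unique global solution $\bp\in\HH+C(\R;X)$ with $\bp(0)=\bp^{in}$. There is $\rho\in C^1(\R)$ such that $\bu(t):=\bp(t)-\HH(\cdot-\rho(t))$ satisfies $\langle u_1(t),H'(\cdot-\rho(t))\rangle=0$ and
\begin{equation}\label{orb}
|\rho(0)|+\sup_{t\in\R}\big(\|\bu(t)\|_X+|\rho'(t)-c|\big)\le C_*\delta .
\end{equation}
\end{thm}

Our main result is the following.

\begin{thm}[Asymptotic stability]\label{T2}
Let $W$ be any smooth potential and $\HH$ any kink satisfying \eqref{subsonic}. There is $K>0$ such that, after decreasing $\delta_*$, the following holds for every solution in Theorem \ref{T1}. Set
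\[
\Omega(t)=\big[-(c_--K\delta^{4/3})t,\ (c_+-K\delta^{4/3})t\big].
\]
\begin{enumerate}
\item[(i)] $\displaystyle\int_0^\infty\Big(|\rho'(t)-c|^2+\int e^{-|x-\rho(t)|}e(\bu)\,dx\Big)dt\le K\delta^2$.
\item[(ii)] If $t_n\to+\infty$ and $x_n\in\Omega(t_n)$, then $\bu(t_n,x_n+\cdot)\rightharpoonup0$ weakly in $X$. In particular $\rho'(t)\to c$ and, for every $\gamma>0$, as $t\to+\infty$,
\begin{equation}\label{unif}
\big\|\phi(t)-H(\cdot-\rho(t))\big\|_{L^\infty(\Omega(t))}+\big\|(1-\gamma\partial_x^2)^{-1}\big[\partial_t\phi(t)+cH'(\cdot-\rho(t))\big]\big\|_{L^\infty(\Omega(t))}\to0 .
\end{equation}
\item[(iii)] $\displaystyle\int_1^\infty\int_{\Omega(t)}e(\bu)\,dx\,\frac{dt}{t}<\infty$.
\end{enumerate}
\end{thm}

The theorem of \cite{MM} treats the $\phi^4$ potential, the speed $c=0$, and fixed compact intervals around $\rho(t)$. Theorem \ref{T2} removes all three restrictions. The region $\Omega(t)$ is new even for that kink.

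\begin{rem}
Let $I$ be a compact interval. By (ii) and Rellich's theorem, $\bu(t,\cdot+\rho(t))\to0$ in $H^s(I)\times H^{s-1}(I)$ for every $s<1$. By (i), the same holds for $s=1$ as $t\to+\infty$ outside a set of finite measure. We do not claim the case $s=1$ along all times. In the arXiv version of \cite[Theorem 1.2]{MM}, the regularized time derivative is measured in $H^1(I)$, which corresponds to this endpoint for $u_2$. As we read it, the proof there (the functional $\mathcal K_2$ in Section 9) controls the $L^2(I)$ norm, and that convergence is contained in \eqref{unif}.
\end{rem}

\begin{rem}
If $W'''(a_+)\ne0$, the state $a_+$ carries small solitary waves of speed $c_+-\varepsilon$ and norm of order $\varepsilon^{3/4}$. This suggests that the exponent $4/3$ is optimal, but we do not prove it.
\end{rem}

It is suggested in \cite{MM} that the shift need not converge for data in the energy space. The next result confirms this and gives the leading term. Put
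\[
\sigma_+=c_++c,\qquad\sigma_-=c_--c,\qquad M=\frac{a_+-a_-}{2}\Big(\frac{c_+-c}{c_++c}+\frac{c_-+c}{c_--c}\Big)>0 .
\]

\begin{thm}[Position of the kink]\label{T3}
In the setting of Theorem \ref{T2}, uniformly for $t\ge1$,
\begin{equation}\label{shift}
\rho(t)=ct-\frac1{M\sigma_+}\int_0^{\sigma_+t}\big(c_+u_1^{in}+u_2^{in}\big)-\frac1{M\sigma_-}\int_{-\sigma_-t}^0\big(c_-u_1^{in}-u_2^{in}\big)+O(\delta t^{1/3}).
\end{equation}
One always has $\rho(t)-ct=o(t^{1/2})$. For each $\beta\in(\frac13,\frac12)$ there are arbitrarily small smooth $\bu^{in}\in X$ for which $t^{-\beta}(\rho(t)-ct)$ has a nonzero limit.
\end{thm}

\subsection{Previous results}
We group the earlier work by model.

For the good Boussinesq equation, orbital stability of solitons goes back to Bona and Sachs \cite{BS}. Virial methods were applied to small solutions in \cite{MPP}, to standing solitons in \cite{Mau}, and to moving solitons in \cite{MM2}. Bae, Cuccagna, Del Santo and Maeda \cite{BCDM} recently proved asymptotic stability of all stable solitons for pure powers $1<p<5$. They close one virial inequality by Kato smoothing, after excluding embedded eigenvalues for those solitons. Their work is the closest to ours in method. To our knowledge, \cite{MM} is the only previous asymptotic stability theorem for a kink of \eqref{model}.

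For capillary fluids, orbital stability of phase boundaries is studied by Benzoni-Gavage, Danchin, Descombes and Jamet \cite{BDDJ}. With dissipation, asymptotic stability is known for Cahn--Hilliard fronts \cite{BKT} and for monotone kinks of a viscous Boussinesq equation \cite{St}.

For the second order equation $\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0$, the static kinks are the same as ours, but the known results depend on the potential. The paper \cite{KMMV} assumes a repulsivity condition, while \cite{KMM,CLY} must deal with an internal mode. Theorem \ref{T2} shows that no such distinction between potentials arises at fourth order.

\subsection{Idea of proofs}
We start from the first virial functional of \cite{MPP,Mau,MM}. It controls the energy of the perturbation at a large scale $A$, up to a compact quadratic form $\K$. In \cite{MM}, this term is handled by three more virial estimates, which use the explicit potential. We replace them by two arguments.

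The first shows that the linearized flow has no embedded eigenvalue, for any $W$ and $c$. It uses only that $H'>0$. When $c=0$, the eigenvalue equation is a real cooperative system, of the kind considered by Leighton and Nehari \cite{LN}. When $c\neq0$ it is complex. We find four quadratic quantities that remain positive along it, because a conserved flux turns the one term of unknown sign into a positive one. This is the main new point.

The second argument shows that $\K$ is negligible on long time windows of fixed length. The plan of closing a single virial estimate by linear theory is that of \cite{BCDM} and the works cited there. We need no resolvent estimate, however. We normalize and pass to a linear limit, as Martel and Merle do in \cite{MaMe1}, and apply the RAGE theorem.

To reach the sound cone, we compare localized momenta along broken subsonic lines. This adapts the monotonicity arguments of \cite{MaMe2,BGS}. Formula \eqref{shift} comes from testing against an approximate solution of the adjoint problem. Stationary adjoint solutions play a similar role for undercompressive viscous shocks \cite{LZ}.

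\subsection*{Organization of this paper}
Sections \ref{S2} and \ref{S3} contain the preliminaries and the proof of Theorem \ref{T1}. The virial estimate is in Section \ref{S4}, the spectral argument in Section \ref{S5}, and the estimate of $\K$ in Section \ref{S6}. Theorems \ref{T2} and \ref{T3} are proved in Sections \ref{S7} and \ref{S8}.

\section{Preliminaries}\label{S2}

\subsection{Linear operators and coercivity}
Set
\[
\LL=-\partial_y^2+V,\quad V=W''(H)-c^2,\quad h=\frac{H''}{H'},\quad \nu_\pm=\sqrt{c_\pm^2-c^2},\quad \nu=\min(\nu_-,\nu_+).
\]
We have $H'=\sqrt{2U(H)}$ and $U''(a_\pm)=\nu_\pm^2>0$. Hence $H-a_\pm$, $V-\nu_\pm^2$, $h\pm\nu_\pm$ and all derivatives of $H$ are $O(e^{-\nu|y|})$ as $y\to\pm\infty$. Since $\LL H'=0$,
\begin{equation}\label{fact}
\LL=-(\partial_y+h)(\partial_y-h).
\end{equation}
Thus $\LL\ge0$ and its kernel is spanned by $H'$. Its essential spectrum is $[\nu^2,\infty)$, so
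\begin{equation}\label{coer}
\langle\LL u,u\rangle\gtrsim\|u\|_{H^1}^2\qquad\text{if }\langle u,H'\rangle=0 .
\end{equation}

\subsection{Local well-posedness near the kink}\label{LWP}
In the variable $y=x-ct$, the pair $(u,p)=(\phi_1-H,\phi_2+c\phi_1)$ solves
\begin{gather*}
\partial_t(u,p)=\mathcal A_0(u,p)+\big(0,\partial_y[U'(H+u)-U'(H)-u]\big),\\
\mathcal A_0(u,p):=\big(\partial_yp,\ \partial_y(u-\partial_y^2u+2cp)\big).
\end{gather*}
By the Fourier transform, $e^{t\mathcal A_0}$ is unitary on each $H^{k+1}\times H^k$. The bracket is Lipschitz on bounded subsets of $H^1$ and of $H^3$, and its $H^3$ norm is at most $C(\|u\|_{H^1})\|u\|_{H^3}$.

The contraction principle therefore gives local existence, uniqueness and continuous dependence in $X$. The solution extends as long as it is bounded in $X$, and $H^3\times H^2$ regularity persists. The energy and virial identities below are computed for such regular solutions. In integrated form, they extend to $X$ by density.

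\subsection{The linearized flow}
The operator $(u,p)\mapsto(\partial_yp,\partial_y(\LL u+2cp))$ is a bounded perturbation of $\mathcal A_0$ on $X$. It generates a group $S(t)$, which fixes $(H',0)$ and conserves $\langle\LL u,u\rangle+\|p\|_{L^2}^2$. By \eqref{coer}, this form is the square of an equivalent Hilbert norm on
\[
X_\perp=\{(u,p)\in X:\ \langle u,H'\rangle=0\}.
\]
Let $\Pi$ be the projection onto $X_\perp$ along $(H',0)$. It preserves the form, and $\Pi S(t)\Pi=\Pi S(t)$. Hence $\UU(t):=\Pi S(t)$ is a strongly continuous unitary group on $X_\perp$. We complexify it when discussing its spectrum.

\section{Orbital stability}\label{S3}

\begin{proof}[Proof of Theorem \ref{T1}]
While $\bp(t)$ stays close in $X$ to the translates of $\HH$, the implicit function theorem gives $\rho(t)$ satisfying the orthogonality condition. Moreover $\|\bu(t)\|_X$ is comparable to the distance to these translates, and $|\rho(0)|\lesssim\delta$. The function $\rho$ is $C^1$ because $\partial_t\phi_1$ is continuous in $H^{-1}$. Define
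\begin{equation}\label{wdef}
y=x-\rho(t),\qquad \lambda=\rho'-c,\qquad \bw=(u,p)(t,y)=(u_1,\ u_2+cu_1)(t,x),
\end{equation}
and $N=W'(H+u)-W'(H)-W''(H)u$, so that $|N|\lesssim u^2$. Then
\begin{equation}\label{eqw}
\partial_tu=\partial_y(p+\lambda u)+\lambda H',\qquad \partial_tp=\partial_y\big(\LL u+N+(2c+\lambda)p\big).
\end{equation}
Differentiating $\langle u,H'\rangle=0$ gives
\begin{equation}\label{lam}
\lambda\big(\|H'\|_{L^2}^2-\langle u,H''\rangle\big)=\langle p,H''\rangle,\qquad\text{hence}\qquad|\lambda|\lesssim|\langle p,H''\rangle| .
\end{equation}

Let $E[\bp]=\int\big[\frac12(\phi_2+c\phi_1)^2+\frac12(\partial_x\phi_1)^2+U(\phi_1)\big]$. Its time derivative is $\int\partial_y\big(p(\LL u+N)+cp^2\big)=0$. Also
\[
E[\bp]-E[\HH]=\tfrac12\langle\LL u,u\rangle+\tfrac12\|p\|_{L^2}^2+O(\|u\|_{H^1}^3).
\]
By \eqref{coer}, $\|\bw(t)\|_X^2\lesssim\delta^2+\|\bw(t)\|_X^3$. A continuity argument and \eqref{lam} give global existence and \eqref{orb}.
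\end{proof}

\section{Asymptotic stability: first estimates}\label{S4}

\subsection{Weighted functions}
We keep the notation \eqref{wdef}. For $A\ge A_0:=\max(1,3/\nu)$, let
\[
\varphi_A(y)=\int_0^y\sech(r/A)\,dr,\qquad \|\bw\|_A^2=\int\sech(y/A)\big[(\partial_yu)^2+u^2+p^2\big]dy .
\]
Then $|\varphi_A|\le\min(|y|,2A)$, $|\varphi_A''|\le A^{-1}\varphi_A'$ and $|\varphi_A'''|\le A^{-2}\varphi_A'$. By Cauchy--Schwarz and \eqref{lam}, uniformly in $A\geq A_0$,
\begin{equation}\label{loc}
|\lambda|+\int(1+|y|)e^{-\nu|y|}(|u|+|p|)\,dy\lesssim\|\bw\|_A .
\end{equation}

\subsection{A virial estimate}
For a Lipschitz curve $\xi(t)$, set
\[
\I_{A,\xi}(t)=\int\varphi_A(x-\xi(t))\,u_1u_2\,dx,\qquad\text{so that}\qquad|\I_{A,\xi}|\lesssim A\delta^2 .
\]

\begin{lem}\label{Lvir}
Write $\varphi=\varphi_A(x-\xi(t))$ and $H=H(x-\rho(t))$. Then $\I_{A,\xi}$ is locally Lipschitz and, for almost every $t$,
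\begin{equation}\label{vir}
\begin{aligned}
\frac{d}{dt}\I_{A,\xi}={}&-\frac12\int\partial_x\varphi\,\big[u_2^2+2\xi'u_1u_2+W''(H)u_1^2+3(\partial_xu_1)^2+O(|u_1|^3)\big]\\
&+\frac12\int\partial_x^3\varphi\,u_1^2+\int\varphi H'\big[N+\lambda(u_2-cu_1)\big].
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
With $G=W'(H+u_1)-W'(H)$, we have
\[
\partial_tu_1=\partial_xu_2+\lambda H',\qquad\partial_tu_2=\partial_x(-\partial_x^2u_1+G)-c\lambda H' .
\]
Integration by parts gives
\[
\int\varphi u_2\partial_xu_2=-\frac12\int\partial_x\varphi\,u_2^2,\qquad -\int\varphi u_1\partial_x^3u_1=-\frac32\int\partial_x\varphi\,(\partial_xu_1)^2+\frac12\int\partial_x^3\varphi\,u_1^2 .
\]
Let $P=W(H+u_1)-W(H)-W'(H)u_1$. Then $u_1\partial_xG=\partial_x(u_1G-P)+H'N$ and $u_1G-P=\frac12W''(H)u_1^2+O(|u_1|^3)$. Together with $\partial_t\varphi=-\xi'\partial_x\varphi$, these give \eqref{vir}.
\end{proof}

\begin{prop}\label{Pvir}
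There are $\delta_1,\mu_0,C_1,R>0$ such that, for all $\delta\le\delta_1$ and all $A\ge A_0$,
\begin{equation}\label{vir1}
\frac{d}{dt}\I_{A,\rho}\le-\mu_0\|\bw\|_A^2+C_1\K(\bw),\qquad \K(\bw):=\int_{-R}^R|u|^2dy+|\langle p,H''\rangle|^2 .
\end{equation}
\end{prop}

\begin{proof}
Take $\xi=\rho$ in \eqref{vir}. We have $u_2^2+2cu_1u_2+W''(H)u_1^2=p^2+Vu^2$ and $|\lambda|+\|u\|_{L^\infty}\lesssim\delta$. Using \eqref{loc} for the last term of \eqref{vir},
\[
\frac{d}{dt}\I_{A,\rho}\le-\frac12\int\varphi_A'\big[p^2+3(\partial_yu)^2+(V-A^{-2})u^2\big]+C\int|y|H'u^2+C\delta\|\bw\|_A^2+C|\lambda|\,\|\bw\|_A .
\]
Choose $R$ so that $V\ge\frac34\nu^2$ and $C|y|H'\le\frac18\nu^2\sech(y/A_0)$ for $|y|\ge R$. Since $A^{-2}\le\nu^2/9$, the first two terms are at most $-3\mu_0\|\bw\|_A^2+C\int_{-R}^Ru^2$, for some $\mu_0>0$ independent of $A$. The third is at most $\mu_0\|\bw\|_A^2$ if $\delta_1$ is small. By \eqref{lam}, the fourth is at most $\mu_0\|\bw\|_A^2+C\langle p,H''\rangle^2$.
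\end{proof}

\section{Absence of embedded eigenvalues}\label{S5}

\subsection{A positivity property}

\begin{prop}\label{Pode}
Let $\kappa\in\R$ and $\omega\in\R\setminus\{0\}$. If $p\in H^4(\R;\mathbb C)$ solves
\begin{equation}\label{ode}
(\LL p')'+2i\kappa p'+\omega^2p=0,
\end{equation}
then $p=0$.
\end{prop}

\begin{proof}
Assume $p\ne0$. We show that $|p|$ is strictly increasing on $\R$, which is absurd.

\emph{Step 1. Quadratic identities.} Put
\[
z_1=p,\qquad z_2=p',\qquad z_3=p''-hp',\qquad z_4=-\LL p'-i\kappa p .
\]
These functions tend to $0$ at $-\infty$. By \eqref{fact} and \eqref{ode},
\begin{equation}\label{zsys}
z_1'=z_2,\qquad z_2'=hz_2+z_3,\qquad z_3'=-hz_3+z_4+i\kappa z_1,\qquad z_4'=\omega^2z_1+i\kappa z_2 .
\end{equation}
For $a,b\in\mathbb C$ write $a\cdot b=\operatorname{Re}(\bar ab)$ and $a\wedge b=\operatorname{Im}(\bar ab)$. Note that $a\wedge ib=a\cdot b$ and $a\cdot ib=-a\wedge b$. Both $z_1\wedge z_4$ and $z_2\wedge z_3$ have derivative $z_2\wedge z_4+\kappa\,z_1\cdot z_2$, and both vanish at $-\infty$. Hence
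\begin{equation}\label{flux}
z_1\wedge z_4=z_2\wedge z_3 .
\end{equation}
Define
\[
q_1=z_1\cdot z_2,\qquad q_2=z_1\cdot z_3,\qquad q_3=z_2\cdot z_3+z_1\cdot z_4,\qquad q_4=z_2\cdot z_4 .
\]
By \eqref{zsys},
\begin{equation}\label{qsys}
\begin{aligned}
q_1'-hq_1&=|z_2|^2+q_2, &\qquad q_2'+hq_2&=q_3,\\
q_3'&=|z_3|^2+\omega^2|z_1|^2+2q_4, & q_4'-hq_4&=\omega^2q_1+z_3\cdot z_4 .
\end{aligned}
\end{equation}
In $q_3'$, the terms containing $\kappa$ cancel because $z_2\cdot iz_1+z_1\cdot iz_2=0$. It remains to understand $z_3\cdot z_4$. The Binet--Cauchy identity in the plane reads
\[
(z_1\cdot z_2)(z_4\cdot z_3)-(z_1\cdot z_3)(z_4\cdot z_2)=(z_1\wedge z_4)(z_2\wedge z_3).
\]
With \eqref{flux}, it becomes
\begin{equation}\label{key}
q_1\,(z_3\cdot z_4)=q_2q_4+(z_2\wedge z_3)^2 .
\end{equation}

\emph{Step 2. The $q_j$ are positive near $-\infty$.} Consider \eqref{zsys} with $h$ replaced by its limit $\nu_-$. It has the solutions $e^{ky}Z(k)$, where
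\[
Z(k)=\big(1,\ k,\ k(k-\nu_-),\ \omega^2/k+i\kappa\big),\qquad k^4-\nu_-^2k^2-2i\kappa k-\omega^2=0 .
\]
For $k=i\zeta$, the last equation is $\zeta^4+\nu_-^2\zeta^2+2\kappa\zeta-\omega^2=0$. This real polynomial is strictly convex and negative at $0$. So it has two simple real roots and two nonreal conjugate roots. The four values of $k$ are therefore distinct, and exactly one has positive real part. Call it $k=k_1+ik_2$.

We now use Levinson's theorem \cite[Ch.~3, Theorem 8.1]{CL}: an integrable perturbation of a constant system with distinct eigenvalues has a basis of solutions asymptotic to the unperturbed exponential solutions. It applies because $h-\nu_-$ is integrable at $-\infty$. Since $z\to0$ there, after multiplying $p$ by a constant we have $z=e^{ky}(Z(k)+o(1))$. Thus $q_j=e^{2k_1y}(Q_j+o(1))$, where $Q_j$ is the value of $q_j$ at $Z(k)$.

The solution $e^{ky}Z(k)$ of the limit system satisfies \eqref{flux} and \eqref{qsys} with $h=\nu_-$. From \eqref{flux} we get $\kappa=k_2(|k|^2+\omega^2|k|^{-2})$. Consequently
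\[
Q_1=k_1>0,\qquad Q_4=\omega^2\frac{k_1^2-k_2^2}{|k|^2}+\kappa k_2=\frac{\omega^2k_1^2}{|k|^2}+k_2^2|k|^2>0 .
\]
From \eqref{qsys}, $2k_1Q_3\ge\omega^2+2Q_4>0$ and $(2k_1+\nu_-)Q_2=Q_3>0$.

\emph{Step 3. Positivity persists.} Let $(-\infty,y_*)$ be the maximal interval on which all four $q_j$ are positive. On it, \eqref{key} gives $z_3\cdot z_4>0$. By \eqref{qsys}, the functions
\[
q_1/H',\qquad H'q_2,\qquad q_3,\qquad q_4/H'
\]
are increasing there. If $y_*$ were finite, they would all be positive at $y_*$, contradicting maximality. Hence $(|p|^2)'=2q_1>0$ on $\R$.
\end{proof}

\subsection{Consequences for the linearized flow}

\begin{prop}\label{Prage}
The generator of $\UU$ has no eigenvalue. For every $\eta>0$ there is $\tau>0$ such that
\begin{equation}\label{rage}
\int_0^\tau\K(\UU(t)\bw_0)\,dt\le\frac\eta2\int_0^\tau\|\UU(t)\bw_0\|_X^2\,dt\qquad\text{for all }\bw_0\in X_\perp .
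\end{equation}
\end{prop}

\begin{proof}
Suppose $\UU(t)(u,p)=e^{i\omega t}(u,p)$ with $\omega\in\R$ and $(u,p)\in X_\perp$. Then, for some $\alpha\in\mathbb C$,
\[
i\omega u=p'+\alpha H',\qquad i\omega p=(\LL u+2cp)' .
\]
These equations give successively $p\in H^2$, $u\in H^4$ and $p\in H^5$. If $\omega=0$, then $p+\alpha H$ is constant, and $a_-\ne a_+$ forces $\alpha=0$ and $p=0$. If $\omega\ne0$, then $i\omega\LL u=\LL p'$. So $p$ solves \eqref{ode} with $\kappa=c\omega$, and $p=0$ by Proposition \ref{Pode}. In both cases $\LL u=0$, and hence $u=0$.

The estimate is the uniform form of the RAGE theorem \cite{RS}; we recall the argument. By Rellich's theorem, $\K(\bw)=(\mathcal C\bw,\bw)_{X_\perp}$ for a compact operator $\mathcal C\ge0$. We claim that
\[
\frac1\tau\int_0^\tau\UU(-t)\,\mathcal C\,\UU(t)\,dt\to0\quad\text{in operator norm as }\tau\to\infty .
\]
By approximation it suffices to take $\mathcal C=(\cdot,f)f$. The squared Hilbert--Schmidt norm of the average is then $\tau^{-2}\int_0^\tau\int_0^\tau|(\UU(t-s)f,f)|^2\,ds\,dt$. This tends to $0$ by Wiener's theorem, since the spectral measure of $f$ has no atoms. The claim implies \eqref{rage}, because $\|\UU(t)\bw_0\|_X\sim\|\bw_0\|_X$ uniformly in $t$.
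\end{proof}

\section{A transfer estimate}\label{S6}

We now carry \eqref{rage} over to the nonlinear flow, with a local norm on the right side.

\begin{prop}\label{Pwin}
For every $\eta>0$ there are $\tau>0$ and $A\ge A_0$ such that every solution in Theorem \ref{T1} with $\delta\le1/A$ satisfies
\begin{equation}\label{win}
\int_{t_0}^{t_0+\tau}\K(\bw(t))\,dt\le\eta\int_{t_0}^{t_0+\tau}\|\bw(t)\|_A^2\,dt\qquad\text{for all }t_0\ge0 .
\end{equation}
\end{prop}

\begin{proof}
Fix $\tau$ as in Proposition \ref{Prage}, and suppose that no $A$ works. After time translations, we obtain for each large $n$ a solution $(\bw_n,\lambda_n)$ of \eqref{eqw} such that $\|\bw_n(t)\|_X+|\lambda_n(t)|\lesssim1/n$ and
\[
\int_0^\tau\K(\bw_n)\,dt>\eta b_n^2,\qquad b_n^2:=\int_0^\tau\|\bw_n\|_n^2\,dt .
\]
In particular $b_n>0$. Let $\tilde\bw_n=(\tilde u_n,\tilde p_n)=\bw_n/b_n$ and $\tilde\lambda_n=\lambda_n/b_n$. Then
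\begin{equation}\label{eqn}
\partial_t\tilde u_n=\partial_y(\tilde p_n+\lambda_n\tilde u_n)+\tilde\lambda_nH',\qquad \partial_t\tilde p_n=\partial_y\big(\LL\tilde u_n+N_n/b_n+(2c+\lambda_n)\tilde p_n\big),
\end{equation}
with $|N_n/b_n|\lesssim|\tilde u_n|/n$.

\emph{Step 1. The weak limit.} We have $\int_0^\tau\|\tilde\bw_n\|_{A_0}^2dt\le1$, and $\tilde\lambda_n$ is bounded in $L^2(0,\tau)$ by \eqref{loc}. Along a subsequence, $\tilde\bw_n$ and $\tilde\lambda_n$ converge weakly in these norms to limits $\tilde\bw=(\tilde u,\tilde p)$ and $\tilde\lambda$. The orthogonality $\langle\tilde u,H'\rangle=0$ passes to the limit. For each $r>0$, the integral of $e(\tilde\bw_n)$ over $(0,\tau)\times(-r,r)$ is at most $\cosh(r/n)$. Letting $n\to\infty$ and then $r\to\infty$, we find
\begin{equation}\label{up}
\int_0^\tau\|\tilde\bw(t)\|_X^2\,dt\le1 .
\end{equation}

The terms $\lambda_n\tilde u_n$, $\lambda_n\tilde p_n$ and $N_n/b_n$ tend to $0$ in $L^2(0,\tau;L^2_{loc})$. Hence, in the sense of distributions,
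\[
\partial_t\tilde\bw=\mathcal A_0\tilde\bw+\big(\tilde\lambda H',\ \partial_y[(V-1)\tilde u]\big).
\]
By \eqref{up}, the last term lies in $L^2(0,\tau;X)$. So Duhamel's formula holds and $\tilde\bw\in C([0,\tau];X)$. By uniqueness, $\tilde\bw(t)=S(t)\tilde\bw(0)+(\int_0^t\tilde\lambda)(H',0)$. Applying $\Pi$, we obtain $\tilde\bw(t)=\UU(t)\tilde\bw(0)$.

\emph{Step 2. Convergence of $\K$.} By \eqref{eqn}, $\partial_t\tilde u_n$ is bounded in $L^2(0,\tau;H^{-1}(-R,R))$, while $\tilde u_n$ is bounded in $L^2(0,\tau;H^1(-R,R))$. The Aubin--Lions lemma gives $\tilde u_n\to\tilde u$ in $L^2((0,\tau)\times(-R,R))$. Moreover
\[
\frac d{dt}\langle\tilde p_n,H''\rangle=-\langle\tilde u_n,\LL H'''\rangle-\big\langle N_n/b_n+(2c+\lambda_n)\tilde p_n,H'''\big\rangle
\]
is bounded in $L^2(0,\tau)$ by \eqref{loc}. Thus $\langle\tilde p_n,H''\rangle\to\langle\tilde p,H''\rangle$ in $L^2(0,\tau)$.

It follows that $\int_0^\tau\K(\tilde\bw)\,dt\ge\eta$. But \eqref{rage} and \eqref{up} bound this integral by $\eta/2$, a contradiction.
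\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S7}

\subsection{Local energy decay}
Take $\tau$ and $A$ from Proposition \ref{Pwin} with $\eta=\mu_0/(2C_1)$, and let $\delta_*\le\min(\delta_1,1/A)$. Integrate \eqref{vir1} over $[0,n\tau]$ and use \eqref{win} on each of the $n$ windows. This gives
\[
\frac{\mu_0}2\int_0^{n\tau}\|\bw\|_A^2\,dt\le2\sup_t|\I_{A,\rho}(t)|\lesssim\delta^2 .
\]
Hence $\int_0^\infty\K(\bw)\,dt\lesssim\delta^2$. Now use \eqref{vir1} again, at an arbitrary scale $B\ge A_0$. Together with \eqref{lam}, it yields
\begin{equation}\label{decay}
\int_0^\infty\lambda^2\,dt\lesssim\delta^2,\qquad\int_0^\infty\|\bw(t)\|_B^2\,dt\lesssim B\delta^2\quad\text{for all }B\ge A_0 .
\end{equation}
This proves (i).

\subsection{Monotonicity along subsonic curves}
The map $\bp(t,x)\mapsto(-\phi_1,\phi_2)(t,-x)$ replaces $W(r)$ by $W(-r)$ and $c$ by $-c$, and exchanges $c_+$ and $c_-$. It therefore suffices to treat the part of $\Omega(t)$ to the right of $\rho(t)$. Set
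\[
B=\delta^{-2/3},\qquad\varepsilon=K_0\delta^{4/3},\qquad v=c_+-\varepsilon,
\]
with $K_0$ fixed below, and take $K\ge2K_0$. For $\delta_*$ small, we have $B\ge A_0$, $\varepsilon\le1$, $|\rho(0)|\le1$ and $\sup|\rho'|<v$. Call a Lipschitz curve $\xi$ \emph{admissible} if $\xi\ge\rho$ and $|\xi'|\le v$.

\begin{lem}\label{Lmon}
There are $K_0,\mu_1>0$ such that every admissible curve satisfies
\begin{equation}\label{mon}
\frac d{dt}\I_{B,\xi}+\mu_1\varepsilon\int\sech\Big(\frac{x-\xi(t)}B\Big)e(\bu)\,dx\le CB\|\bw\|_B^2 .
\end{equation}
\end{lem}

\begin{proof}
We estimate the terms of \eqref{vir}, with $A=B$. By \eqref{loc}, the last one is $O(B\|\bw\|_B^2)$.

Next, $\partial_x\varphi\,|W''(H)-c_+^2|\lesssim\sech(y/B)$. For $y\ge0$ this follows from the decay of $W''(H)-c_+^2$. For $y\le0$ it follows from $x-\xi\le y\le0$. So we may replace $W''(H)$ by $c_+^2$, at a cost $O(\|\bw\|_B^2)$. Since $|\xi'|\le v$,
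\[
u_2^2+2\xi'u_1u_2+c_+^2u_1^2\ge\frac\varepsilon{c_+}\big(u_2^2+c_+^2u_1^2\big).
\]

For the cubic term, let $f=(\partial_x\varphi)^{1/2}u_1$. The Gagliardo--Nirenberg inequality gives
\[
\int\partial_x\varphi\,|u_1|^3\le\|u_1\|_{L^2}\|f\|_{L^4}^2\lesssim\delta\|f\|_{L^2}^{3/2}\|\partial_xf\|_{L^2}^{1/2}.
\]
Also $\|\partial_xf\|_{L^2}^2\le2\int\partial_x\varphi\,(\partial_xu_1)^2+B^{-2}\|f\|_{L^2}^2$, and $B^{-2}=\delta^{4/3}$. By Young's inequality, the cubic term and the term with $\partial_x^3\varphi$ together contribute at most
\[
\frac12\int\partial_x\varphi\,(\partial_xu_1)^2+C_2\delta^{4/3}\int\partial_x\varphi\,u_1^2,
\]
where $C_2$ does not depend on $K_0$. Choosing $K_0=4C_2/c_+$ gives \eqref{mon}.
\end{proof}

From now on $\delta$ is fixed. By \eqref{decay}, the right side of \eqref{mon} is integrable on $(0,\infty)$. The curve $\rho$ is admissible and $\I_{B,\rho}$ is bounded. Hence $\I_{B,\rho}(t)$ has a limit $\I_\infty$ as $t\to+\infty$.

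\subsection{End of proof}
Let $t_n\to+\infty$ and $\rho(t_n)\le x_n\le(c_+-2\varepsilon)t_n$. The curves
\[
\xi_n(t)=\max\big\{\rho(t),\ x_n-v|t-t_n|\big\}
\]
are admissible, and $\xi_n(t_n)=x_n$. Since $\sup|\rho'|<v$, we have $\xi_n(t)=\rho(t)$ for all large $t$. For $0\le t\le t_n$,
\[
x_n-v|t-t_n|\le vt-\varepsilon t_n,\qquad\rho(t)\ge-1-vt .
\]
So $\xi_n(s_n)=\rho(s_n)$ at the time $s_n=(\varepsilon t_n-1)/(2v)$, which is less than $t_n$ and tends to $+\infty$. Integrating \eqref{mon} from $s_n$ to $\infty$,
\[
\mu_1\varepsilon\int_{s_n}^\infty\!\!\int\sech\Big(\frac{x-\xi_n(t)}B\Big)e(\bu)\,dx\,dt\le\I_{B,\rho}(s_n)-\I_\infty+CB\int_{s_n}^\infty\|\bw\|_B^2\,dt\longrightarrow0 .
\]

On $[t_n,t_n+1]$ we have $|\xi_n-x_n|\le v$. Thus, for $\chi\in C_c^\infty(\R)$ and $j=1,2$, the functions $t\mapsto\langle u_j(t_n+t,x_n+\cdot),\chi\rangle$ tend to $0$ in $L^2(0,1)$. By the equations and \eqref{orb} they are uniformly Lipschitz, so they tend to $0$ at $t=0$. As $\bu$ is bounded in $X$, this proves $\bu(t_n,x_n+\cdot)\rightharpoonup0$.

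Taking $x_n=\rho(t_n)$ and using \eqref{lam}, we get $\rho'\to c$. Next, $\partial_t\phi+cH'(\cdot-\rho)=\partial_xu_2$. The values at $0$ of $u_1$ and of $(1-\gamma\partial_x^2)^{-1}\partial_xu_2$ are bounded linear functionals of $\bu\in X$. Since the points $x_n\in\Omega(t_n)$ are arbitrary, \eqref{unif} follows. This proves (ii).

For (iii), use the admissible curves $\xi_\theta(t)=\max\{\rho(t),\theta t\}$ with $|\theta|\le v$. By \eqref{mon} and \eqref{decay},
\begin{equation}\label{avg}
\int_{-v}^v\int_0^\infty\!\!\int\sech\Big(\frac{x-\xi_\theta(t)}B\Big)e(\bu)\,dx\,dt\,d\theta<\infty .
\end{equation}
Let $t\ge1$ be so large that $\rho(t)\ge-vt$, and let $\rho(t)\le x\le(c_+-2\varepsilon)t$. For $\theta\in[x/t,(x+\varepsilon)/t]\subset[-v,v]$ we have $\xi_\theta(t)=\theta t\in[x,x+\varepsilon]$. So the $\theta$-integral of the weight in \eqref{avg} is at least $\varepsilon/(2t)$. This gives (iii). \qed

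\section{Proof of Theorem \ref{T3}}\label{S8}

\subsection{An approximate adjoint solution}
Let $g$ be the affine function of $H$ with $g(\pm\infty)=\pm1/\sigma_\pm$, and let $f=1-2cg$. Then
\[
f(\pm\infty)=\frac{c_\pm\mp c}{\sigma_\pm}=\frac{\nu_\pm^2}{\sigma_\pm^2}.
\]
Therefore
\begin{equation}\label{fg}
\LL g'=0,\qquad f+2cg=1,\qquad|f-Vg^2|\lesssim e^{-\nu|y|},\qquad\int fH'=M .
\end{equation}
Let $\Gamma(y)=\int_0^yg$, so that $\Gamma(y)=|y|/\sigma_\pm+O(1)$ for $\pm y\ge0$. Fix a smooth function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $T\ge1$, set
\[
\ell=T^{2/3},\qquad\Theta(t,y)=\chi\Big(\frac{t+\Gamma(y)-T}\ell\Big),\qquad\Theta_j=\partial_t^j\Theta .
\]
Then $\partial_y\Theta_j=g\Theta_{j+1}$. The function $\Theta$ has compact support in $y$ and vanishes for $t\ge CT$. For $j=1,2,3$,
\begin{equation}\label{theta}
|\Theta_j|\lesssim\ell^{-j},\qquad\|\Theta_j(t,\cdot)\|_{L^2}\lesssim\ell^{1/2-j},\qquad\|\Theta_j(\cdot,y)\|_{L^1}\lesssim1 .
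\end{equation}

Let $\mathcal J(t)=\int\Theta\,(fu+gp)\,dy$, and differentiate using \eqref{eqw}. The coefficient of the term linear in $p$ is $g\Theta_1-\partial_y[(f+2cg)\Theta]=0$. Hence
\begin{equation}\label{dJ}
\mathcal J'=\lambda\int\Theta fH'+\int\mathcal Ru-\int\partial_y(g\Theta)(N+\lambda p)-\lambda\int\partial_y(f\Theta)\,u,
\end{equation}
where $\mathcal R=f\Theta_1-\LL(g'\Theta+g^2\Theta_1)$. Expanding and using \eqref{fg},
\[
|\mathcal R|\lesssim e^{-\nu|y|}(|\Theta_1|+|\Theta_2|)+|\Theta_3| .
\]

\subsection{End of proof}
We integrate \eqref{dJ} over $(0,\infty)$. By \eqref{theta} and \eqref{orb}, the term with $\mathcal R$ contributes $O(\delta+\delta T\ell^{-5/2})=O(\delta)$.

For the last two terms, note that $|\partial_y(g\Theta)|+|\partial_y(f\Theta)|\lesssim e^{-\nu|y|}+|\Theta_1|$. By \eqref{loc}, \eqref{decay} and \eqref{theta}, their contribution is bounded by a constant times
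\[
\int_0^\infty\|\bw\|_{A_0}^2\,dt+\int_0^{CT}\big(\delta^2\ell^{-1}+\delta\ell^{-1/2}|\lambda|\big)dt\lesssim\delta^2T^{1/3}.
\]

For the first term, $\|\Theta(\cdot,y)-\mathbf 1_{[0,T]}\|_{L^2(0,\infty)}\lesssim(\ell+|y|)^{1/2}$. So by \eqref{decay} and \eqref{fg}, it contributes $M\int_0^T\lambda\,dt+O(\delta\ell^{1/2})$. Since $\mathcal J$ vanishes for large $t$ and $|\rho(0)|\lesssim\delta$,
\[
M\big(\rho(T)-cT\big)=-\mathcal J(0)+O(\delta T^{1/3}).
\]

It remains to compute $\mathcal J(0)$. The function $\Theta(0,\cdot)$ differs from $\mathbf 1_{[-\sigma_-T,\sigma_+T]}$ on a set of measure $O(\ell)$, so this replacement costs $O(\delta\ell^{1/2})$. Replacing $f$ and $g$ by their limits on each half-line costs $O(\delta)$, and
\[
f(\pm\infty)u+g(\pm\infty)p=\frac{c_\pm u_1\pm u_2}{\sigma_\pm}.
\]
Finally, replacing $\bu(0,\cdot+\rho(0))$ by $\bu^{in}$ costs $O(\delta)$, because $|\rho(0)|+\|\HH-\HH(\cdot-\rho(0))\|_{L^1}\lesssim\delta$. This proves \eqref{shift}.

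For $t\ge t_0$, Cauchy--Schwarz gives $|\int_{t_0}^t\lambda|\le t^{1/2}\|\lambda\|_{L^2(t_0,\infty)}$. Letting $t\to\infty$ and then $t_0\to\infty$, we obtain $\rho(t)-ct=o(t^{1/2})$.

Now let $\frac13<\beta<\frac12$ and $\bu^{in}=\big(\epsilon(1+x^2)^{(\beta-1)/2},0\big)$, with $\epsilon\ne0$ small. This belongs to $X$, and \eqref{shift} gives
\[
\lim_{t\to+\infty}\frac{\rho(t)-ct}{t^\beta}=-\frac{\epsilon}{M\beta}\big(c_+\sigma_+^{\beta-1}+c_-\sigma_-^{\beta-1}\big)\ne0 .
\]
The proof of Theorem \ref{T3} is complete. \qed

\end{document}
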